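# Moduli Spaces of Minimal Surfaces with Many Embedded Planar Ends

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $M$ be a compact Riemann surface of genus $g\ge1$ with a spin structure, and let $n>60g$. The conformal minimal immersions of $M$ into $\mathbb R^3$ with $n$ embedded planar ends and this spin structure are shown to form, modulo similarities, a connected space of dimension exactly $2n+2-6g$. When the conformal type and the spin structure vary, the moduli space has dimension $2n-4$ at every point. It has exactly two components, distinguished by the Arf invariant.

## Introduction

Kusner and Schmitt [10] describe a complete minimal surface with embedded planar ends by two meromorphic sections of a spin structure:

$$(s_1,s_2)\longmapsto \operatorname{Re}\int\big(s_1^2-s_2^2,\ i(s_1^2+s_2^2),\ 2s_1s_2\big).$$

They show that the admissible positions of the ends form a determinantal variety, and they ask for the dimension and topology of the resulting moduli spaces. Their Theorem 21 says that spheres with $n=2p$ ends depend on exactly $2n-4$ real parameters when $2\le p\le7$. Here we prove this dimension formula in every positive genus, and find the components, once the number of ends exceeds a linear function of the genus.

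The closest earlier results are these:

- in genus zero, nonflat examples exist exactly for $n=4,6$ and $n\ge8$, and their inversions give all nonround Willmore spheres (Bryant [4], [5]; see Heller [8] for odd $n$ and its history);
- tori with four ends were constructed by Costa [6], and on every conformal type in [10]; Bohle and Taimanov [3] relate planar-ended tori to elliptic solitons;
- for fixed ends in any genus, the solutions are described in [11, Theorem 10], provided periods and branch points are allowed;
- Pérez and Ros [14] give the local structure of spaces of minimal surfaces with embedded ends under a nondegeneracy hypothesis.

For $g\ge1$ and $n>60g$ we prove the following, with no nondegeneracy or genericity hypothesis:

- on **every** compact Riemann surface of genus $g$, and for **every** spin structure, the minimal immersions with $n$ embedded planar ends form a nonempty connected moduli space, of real dimension $2n+2-6g$ at each point (Theorem 15);
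- the moduli space of all oriented minimal surfaces of genus $g$ with $n$ embedded planar ends has real dimension $2n-4$ at each point, and has exactly two components (Theorem 16);
- two such surfaces can be joined through such surfaces if and only if their compactifications are regularly homotopic (Theorem 16).

A linear lower bound on $n$ is necessary in the first statement. We do not claim that the constant $60$ is optimal; see section 13.

Part I attaches a skew tensor of rank at most four, called an obstruction, to each solution at which the equations are degenerate. Part II shows that obstructions are rare. Whenever exactly two ends collide, a differential attached to the obstruction acquires a double zero, whereas a large family of divisors must contain members with many such collisions. Part III uses collisions of two and of three ends to prove that the determinantal variety is irreducible, and deduces the classification.

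Several ideas are borrowed. The use of isotropic subspaces is due to Mumford [12] and Harris [7]. Wronskians of spinors govern deformations in the work of Nagaraj [13] and Pirola [16] on compact curves. Restrictions on colliding poles, including the triangular numbers of Lemma 6, are familiar from Airault, McKean and Moser [1]. Section 8 combines period killing by quadrics, in the spirit of Pirola [17], with the complex conformal transformations of null curves used by Bryant [5].

# Part I
**Deformations and Obstructions**

## 1 Spinor data and periods

This part sets up the equations for the moduli space and describes how they can degenerate.

Fix a compact Riemann surface $M$ of genus $g\ge1$, with canonical bundle $K$, and a spin structure $S$, so that $S^2=K$. Write $M_n$ for the variety of effective divisors of degree $n$. We always assume $n\ge\max(g,2)$. Then for $D\in M_n$,

$$H^1(S(D))=0,\qquad H^0(S(-D))=0,\qquad \dim H^0(S(D))=n.$$

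In a local coordinate $z$ we omit the factor $\sqrt{dz}$. Dimensions are complex unless called real.

For a reduced divisor $P$, let $\mathcal K_P$ be the space of sections of $S(P)$ whose Laurent expansion at each point of $P$ has zero constant term. This condition does not depend on the coordinate. Put

$$\mathcal X=\{(P,s)\mid P\in M_n\text{ is reduced, and } s=(s_1,s_2)\in\mathcal K_P^2\text{ generates }S(P)\text{ at every point}\}.$$

The sections $s_1,s_2$ are necessarily independent. The forms $s_is_j$ have no residues, so there is a period map

$$\operatorname{Per}:\mathcal X\to H^1(M,\mathbb C)^3,\qquad (P,s)\mapsto\big[s_1^2-s_2^2,\ i(s_1^2+s_2^2),\ 2s_1s_2\big].$$

It is homogeneous of degree two in $s$. It is algebraic, since cup products with fixed differentials of the second kind are sums of residues.

Let $\Lambda=iH^1(M,\mathbb R)^3$. By [10, Theorems 5 and 13], the points of $\operatorname{Per}^{-1}(\Lambda)/\pm1$ are the complete conformal minimal immersions with $n$ embedded planar ends, compactification $M$ and spin structure $S$, up to translation. Rotations and dilations act through the free and proper action of $\mathbb R^+\times\mathrm{SU}(2)$ on $s$ [10, section 9]. The moduli space is therefore

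$$\mathcal M_n(M,S)=\operatorname{Per}^{-1}(\Lambda)\big/\big(\mathbb R^+\times \mathrm{SU}(2)\big).$$

## 2 Regular points

Dropping the condition on constant terms in the definition of $\mathcal X$ gives a manifold $\mathcal E$ of dimension $3n$. Near a point of $\mathcal X$, fix a coordinate at each end and write

$$s=\frac{v_p}{z-p}+c_p+w_p(z-p)+\cdots,\qquad v_p,c_p,w_p\in\mathbb C^2 .$$

Then $\mathcal X$ is given by the $2n$ equations $c_p=0$. The residue theorem gives

$$\sum_p\,(v_pc_p^t+c_pv_p^t)=0\quad\text{on }\mathcal E. \tag{2.1}$$

At a point of $\mathcal X$ the $v_p$ span $\mathbb C^2$, for otherwise a nonzero combination of $s_1,s_2$ would lie in $H^0(S(-P))$. So (2.1) locally expresses three of the equations in terms of the other $2n-3$.

Choose smooth closed forms $\alpha_1,\dots,\alpha_{2g}$ which vanish near $P$ and give a basis of $H^1(M,\mathbb C)$. The $6g$ functions $\int_M\alpha_k\wedge s_is_j$ extend linear coordinates of $\operatorname{Per}$ to a neighborhood in $\mathcal E$. Call $(P,s)$ *regular* if these functions and the $2n-3$ equations have independent differentials. Counting equations gives the following.

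**Lemma 1.** *Every component of $\mathcal X$ has dimension at least $n+3$, and every component of a fiber of $\operatorname{Per}$ has dimension at least $n+3-6g$. The regular points form a smooth Zariski open set $\mathcal X^{\rm reg}$ of dimension $n+3$, possibly empty, on which $\operatorname{Per}$ is a submersion.*

## 3 Obstructions

Let $\widetilde M$ be the universal cover of $M$. For an effective divisor $D$, let $E_D$ be the space of sections $t$ of $S(D)$ over $\widetilde M$ such that $\gamma^*t-t$ descends to $M$ for every deck transformation $\gamma$. For a basis $\chi_k$ of $\operatorname{Hom}(\pi_1M,\mathbb C)$ we can then write $\gamma^*t-t=\sum\chi_k(\gamma)\sigma_k$. The vector $(t,\sigma_1,\dots,\sigma_{2g})$ identifies $E_D$ with $H^0(S(D)\otimes U)$, where $U$ is a fixed flat extension of $\mathcal O^{2g}$ by $\mathcal O$. In degrees at least $g$ the corresponding $H^1$ vanishes, so the $E_D$ form an algebraic vector bundle.

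The *support* of $\omega\in\bigwedge^2E_D$ is the smallest subspace $L$ with $\omega\in\bigwedge^2L$, and the *rank* of $\omega$ is $\dim L$. In a coordinate we regard $\sigma\wedge\tau$ as the function $\sigma(z)\tau(w)-\tau(z)\sigma(w)$, and set

$$T_k(z)=\partial_z^k\partial_w^{k+1}\omega(z,w)\big|_{w=z},\qquad \varphi=T_0\,dz^2 .$$

Thus $\varphi$ is the linear extension of the Wronskian $\sigma\,d\tau-\tau\,d\sigma$. If $\omega$ is invariant under deck transformations, $\varphi$ is a meromorphic quadratic differential on $M$.

Part III will require extra poles along a fixed effective divisor $B$. If $B$ is not mentioned, it is zero.

**Definition 2.** *Let $P$ be reduced and disjoint from $B$. An* obstruction *at $P$ relative to $B$ is a nonzero deck-invariant $\omega\in\bigwedge^2E_{B+P}$ such that*

(a) *$\omega$ has rank at most four;*

(b) *the sections in its support have zero constant term at all points over $P$;*

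(c) *$\varphi$ has no pole on $P$.*

The flat connection of $U$ and the automorphisms of $U$ induced by deck transformations are algebraic, by GAGA. So these conditions are algebraic.

**Theorem 3.** *If $(P,s)\in\mathcal X$ is not regular, there is an obstruction at $P$ of the form $\omega=s_1\wedge t_1+s_2\wedge t_2$.*

*Proof.* Since the point is not regular, there is a relation

$$2\pi i\sum_p\mu_p\cdot\delta c_p=\int_M\sum_{i,j}\alpha_{ij}\wedge s_i\,\delta s_j \tag{3.1}$$

valid for all tangent vectors to $\mathcal E$. Here $\mu_p\in\mathbb C^2$, and $\alpha=\sum A_k\alpha_k$ with constant symmetric matrices $A_k$. We may take the relation not to come from (2.1). That is, it is not of the form $\alpha=0$, $\mu_p=Cv_p$ with $C$ symmetric.

We first find a pair $\tau$ of smooth sections of $S$ on $M\setminus P$ with

$$\bar\partial\tau=-\alpha^{0,1}s,\qquad \tau=\frac{\mu_p}{z-p}+u_p(z-p)+\cdots\ \text{ near each }p .$$

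Let $\tau_0$ be the sum of cutoffs of the terms $\mu_p/(z-p)$. By Serre duality, the equation for $\tau-\tau_0$ can be solved in $S(-P)$ if $\alpha^{0,1}s+\bar\partial\tau_0$ pairs to zero with $H^0(S(P))^2$. By Stokes' theorem, this is (3.1) for the variations which fix $P$.

For an arbitrary variation, Stokes' theorem shows that the right side of (3.1) equals $2\pi i\sum\operatorname{res}_p(\tau\cdot\delta s)$. Also

$$\delta s=\frac{v_p\,\delta p}{(z-p)^2}+\frac{\delta v_p}{z-p}+(\delta c_p-w_p\,\delta p)+\cdots,$$

so that

$$\operatorname{res}_p(\tau\cdot\delta s)=\mu_p\cdot\delta c_p+(u_p\cdot v_p-\mu_p\cdot w_p)\,\delta p .$$

The $\delta p$ are arbitrary. Hence $u_p\cdot v_p=\mu_p\cdot w_p$ for every $p$.

Let $a$ be a symmetric primitive of $\alpha$ on $\widetilde M$, with $a=0$ if $\alpha=0$, and put $t=as+\tau$. Then $t$ is meromorphic. It has zero constant terms over $P$, since $a$ is locally constant there. Each deck transformation adds to $t$ a constant symmetric matrix times $s$, so $\omega=s_1\wedge t_1+s_2\wedge t_2$ is invariant. The polar part of $T_0$ at $p$ is

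$$\frac{2(u_p\cdot v_p-\mu_p\cdot w_p)}{z-p}=0.$$

Finally, if $\omega=0$, Cartan's lemma gives $t=Cs$ with $C$ constant and symmetric. Then $\alpha$ has no periods, so $\alpha=0$ and $\mu_p=Cv_p$. This was excluded. □

# Part II
**Colliding Ends**

## 4 Collisions of two and three ends

This part bounds the dimension of the set of divisors which carry an obstruction. We first compute the limit of the condition on constant terms when ends collide. We then see what a collision does to an obstruction, and count collisions.

Let $\varpi$ be a polynomial with simple roots, all in a disc. Write a function on the disc with at most simple poles at these roots as $f=\rho/\varpi+h$, where $\deg\rho<\deg\varpi$ and $h$ is holomorphic. Its constant terms at the roots vanish if and only if

$$\varpi''\rho-2\varpi'\rho'\equiv2\varpi'^2h\pmod\varpi. \tag{4.1}$$

**Lemma 4.** *In each of the following families, (4.1) extends holomorphically to all parameter values as a system of $\deg\varpi$ independent linear conditions.*

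(i) *For $\varpi=z^2-e$, the condition at $e=0$ is that $f$ be holomorphic.*

(ii) *For $\varpi=z^3+3ez+e\lambda$, the condition at $e=0$ is that $f$ lie in*

$$\theta_\lambda=\Big\{c\Big(\frac1z+\frac\lambda{z^2}\Big)+h\ \Big|\ c\in\mathbb C,\ h(0)+\lambda h'(0)=0\Big\}.$$

*Proof of (i):* If $h\equiv h_0+h_1z$ modulo $\varpi$, then (4.1) says $\rho=4e(h_0-h_1z)$.

*Proof of (ii):* Put $\rho_0=z^2+\lambda z-e$. For $\rho=1,z,\rho_0$, the left side of (4.1) is $6z,\ -6e,\ -6\varpi$ respectively. Also $\varpi'^2\equiv-9e\rho_0$. Write $\rho_0h\equiv\kappa_0+\kappa_1z+\kappa_2z^2$. For $e\neq0$, equation (4.1) becomes

$$\kappa_2=0,\qquad \rho\in-3e\kappa_1+3\kappa_0z+\mathbb C\rho_0 .$$

These three conditions are independent for all $(e,\lambda)$. At $e=0$ we have $\kappa_0=0$ and $\kappa_2=h(0)+\lambda h'(0)$. □

## 5 Obstructions at a collision

**Lemma 5.** *Let $\omega\ne0$ be deck-invariant, of rank at most four.*

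(i) *If $\varphi\equiv0$, then $\omega$ has rank four, and $q=T_1\,dz^4$ is a nonzero meromorphic quartic differential on $M$.*

(ii) *Suppose the support of $\omega$ has at most simple poles at $z=0$, and that* (b) *and* (c) *hold there. Then*

$$T_1=-\frac{2T_0(0)}{z^2}-\frac{3T_0'(0)}z+O(1).$$

(iii) *If in addition $\varphi\equiv0$, then*

$$T_2=-\frac{4T_1(0)}{z^2}-\frac{5T_1'(0)}z+O(1).$$

*Proof of (i):* Write $\omega(z,w)=\langle\psi(z),\psi(w)\rangle$, where the values of $\psi$ span a symplectic space of dimension two or four. If $T_0=\langle\psi,\psi'\rangle$ vanishes identically, so does $\langle\psi,\psi''\rangle$. Then $\omega$ vanishes to third order on the diagonal. Its third derivative $\langle\psi,\psi'''\rangle=-T_1$ is therefore a section of $S^2K^3=K^4$.

In dimension two, $T_0\equiv0$ would confine $\psi$ to a line. In dimension four, $T_0\equiv T_1\equiv0$ would make the span of $\psi,\psi',\psi''$ isotropic. These vectors would then be dependent, confining $\psi$ to a plane. Both conclusions are impossible.

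*Proof of (ii) and (iii):* Expand $\omega=\sum_{i<j}\omega_{ij}(z^iw^j-z^jw^i)$, with indices in $\{-1,1,2,\dots\}$. The term with indices $i,j$ contributes to $T_0,T_1,T_2$ respectively $\omega_{ij}$ times

$$(j-i)z^{i+j-1},\qquad ij(j-i)z^{i+j-3},\qquad ij(i-1)(j-1)(j-i)z^{i+j-5}.$$

Put $a_j=\omega_{-1,j}$. The polar part of $T_0$ is $2a_1/z$, so (c) means $a_1=0$. Then

$$\begin{aligned}
T_0&=3a_2+4a_3z+(5a_4+\omega_{12})z^2+(6a_5+2\omega_{13})z^3+\cdots,\\
T_1&=-6a_2z^{-2}-12a_3z^{-1}+(2\omega_{12}-20a_4)+(6\omega_{13}-30a_5)z+\cdots,\\
T_2&=12a_2z^{-4}+48a_3z^{-3}+120a_4z^{-2}+240a_5z^{-1}+O(1).
\end{aligned}$$

This gives (ii). If $T_0\equiv0$, then $a_2=a_3=0$, $T_1(0)=-30a_4$ and $T_1'(0)=-48a_5$. This gives (iii). □

Fix $B$, of degree $b$. Let $\mathcal Z$ be the set of pairs $(P,[\omega])$, where $P\in M_n$ and $\omega$ is an obstruction at $P$ relative to $B$. Let $\overline{\mathcal Z}$ be its closure in the compact projective bundle $\mathbb P(\bigwedge^2E_{B+P})$ over $M_n$. At every point of the closure, $\omega$ is invariant and of rank at most four. By continuity, (b) holds at the simple points of $P$ outside $B$.

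A *double point* of a divisor will always mean a point of multiplicity exactly two.

**Lemma 6.** *Let $(P,[\omega])\in\overline{\mathcal Z}$.*

(i) *The differential $\varphi$ lies in $H^0(K^2(2B))$. It vanishes at least twice at each double point of $P$ outside $B$.*

(ii) *If $\varphi\equiv0$, then $q$ is a nonzero element of $H^0(K^4(4B))$.*

(iii) *Suppose $(P,[\omega])$ is a limit of points $(P_j,[\omega_j])\in\overline{\mathcal Z}$ with $\varphi_j\equiv0$. Let $x\notin B$ be a double point of $P$ which is a limit of two simple points of $P_j$. Then $q$ vanishes at least twice at $x$.*

(iv) *If $\omega$ has rank two, $x\notin B$ and $\varphi(x)\ne0$, then the multiplicity of $P$ at $x$ is a triangular number.*

*Proof of (i):* Choose obstructions $\omega_j\to\omega$ at divisors $P_j\to P$. The differentials $\varphi_j\in H^0(K^2(2B))$ converge off a finite set, hence in that space.

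Center $z$ at a point $x\notin B$ of multiplicity $\ell$ in $P$. Subtract from $T_1(\omega_j)$ its polar parts at the $\ell$ nearby points of $P_j$, given by Lemma 5(ii). The remainders are holomorphic and converge on a small circle. By the maximum principle,

$$T_1=-\frac{2\ell\, T_0(0)}{z^2}-\frac{3\ell\, T_0'(0)}z+O(1). \tag{5.1}$$

If $\ell=2$, Lemma 4(i), applied in each variable, shows that $\omega(z,w)$ is holomorphic near $(0,0)$. So $T_1$ has no pole, and $T_0(0)=T_0'(0)=0$.

*Proof of (ii):* By (5.1), $q$ has no pole outside $B$. At a point of multiplicity $\ell\ge1$ in $B$, put $\beta=z^\ell$. The formula for $T_1$ on monomials shows that $T_1(\omega_j)$ has a pole of order at most $2\ell+2$ there. So $\beta^4T_1(\omega_j)$ has nearby poles only on $P_j$.

The coefficients of its polar parts are combinations of values of $\beta^4T_0$, $\beta^3\beta'T_0$ and $\beta^4T_0'$, formed from $\omega_j$. They tend to zero, because the holomorphic functions $\beta^2T_0(\omega_j)$ do. Hence $\beta^4T_1$ is holomorphic. Finally, $q\neq0$ by Lemma 5(i).

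*Proof of (iii):* Repeat the argument for (i) with $T_2$ in place of $T_1$, using Lemma 5(iii).

*Proof of (iv):* Choose $z$ with $\varphi=dz^2$. In the notation of Lemma 5 we have $\langle\psi,\psi'\rangle=1$, and hence $\psi''=-T_1\psi$. By (5.1), $-T_1=2\ell/z^2+O(1)$. The order $j$ of a nonzero meromorphic solution therefore satisfies $j(j-1)=2\ell$. □

## 6 Counting double points

For $x\in M$, the hypersurface $x+M_{n-1}$ is ample in $M_n$ [2, Chapter VII, Proposition 2.2]. So a closed irreducible subvariety of dimension $d\ge1$ meets it in dimension at least $d-1$. This can be repeated in $M_{n-1}$.

The *fixed part* of a closed irreducible $W\subset M_n$ is the largest divisor contained in all its members. If the fixed part has degree $f$, set

$$\iota(W)=3\dim W-2(n-f).$$

Note that $\iota(W)\le1$ when $\dim W\le1$.

**Lemma 7.** *Let $k\ge0$, suppose $\iota(W)>2k+1$, and let $T\subset M$ be finite. Then $W$ contains a closed irreducible $W'$, with $\iota(W')\ge\iota(W)-2k-2$, whose general member has at least $k+1$ double points outside $T$.*

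*Proof.* Put $W_0=W$. If $\dim W_{j-1}\ge2$, choose $x_j$ outside $T$ and outside the fixed part of $W_{j-1}$. Let $W_j$ be a component of $\{P\in W_{j-1}\mid P\ge2x_j\}$.

Let $k_j$ be the number of points among $x_1,\dots,x_j$ which are double in the general member of $W_j$. In passing from $W$ to $W_j$, the dimension drops by at most $2j$, and the degree of the fixed part grows by at least $3j-k_j$. Hence

$$\iota(W_j)\ge\iota(W)-2k_j .$$

As long as $k_j\le k$, we have $\iota(W_j)>1$, so the construction can continue. It must stop eventually, and $k_j\le k_{j-1}+1$. So $k_j=k+1$ for some $j$. □

**Theorem 8.** (i) *The set of $P\in M_n$ which carry an obstruction relative to $B$ has dimension at most $(2n+12g+6b-9)/3$.*

(ii) *For $B=0$, the cone of obstructions at a given $P$ has dimension at most $10g-8$.*

*Proof of (i):* Put $k'=2g-2+b$ and $k''=4g-4+2b$. These are half the degrees of $K^2(2B)$ and $K^4(4B)$. Let $W$ be a component of the image of $\overline{\mathcal Z}$ in $M_n$. It suffices to show that

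$$\iota(W)\le2k'+2k''+3=12g+6b-9 .$$

Suppose not. Lemma 7 gives $W'\subset W$ with $\iota(W')>2k''+1$, whose general member has more than $k'$ double points outside $B$. By Lemma 6(i), $\varphi\equiv0$ at every point of $\overline{\mathcal Z}$ over such a member. By compactness, every member of $W'$ lies under a point of $\overline{\mathcal Z}$ with $\varphi\equiv0$.

Suppose a general member of $W'$ has $\ell$ multiple points outside the fixed part. Fixing their positions lowers the dimension by at most $\ell$, and adds at least $2\ell$ to the degree of the fixed part. So $\iota$ does not decrease. We may therefore assume that the general member of $W'$ is reduced outside the fixed part.

Apply Lemma 7 again. Some $P\in W'$ has more than $k''$ double points outside $B$ and outside the fixed part of $W'$. Approximate $P$ by general members of $W'$, lift these to points of $\overline{\mathcal Z}$ with $\varphi\equiv0$, and pass to a convergent subsequence. By Lemma 6(ii) and (iii), the limit has a nonzero $q\in H^0(K^4(4B))$ with more than $2k''$ zeros. This is impossible.

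*Proof of (ii):* The invariant tensors satisfying (b) and (c) form a vector space. By Lemma 5(ii), $q$ is holomorphic on the subspace where $\varphi\equiv0$. (The computation there, and the fact that $q$ is a quartic differential, do not use the rank.) So the subspace where $\varphi$ and $q$ both vanish has codimension at most

$$h^0(K^2)+h^0(K^4)\le10g-8.$$

By Lemma 5(i), it meets the closed cone of tensors of rank at most four only at $0$. □

## 7 The set of irregular points

**Theorem 9.** $\dim(\mathcal X\setminus\mathcal X^{\rm reg})\le\frac23n+14g-5$.

*Proof.* By Theorem 3, it suffices to bound the set of triples $(P,s,[\omega])$ with $(P,s)\in\mathcal X$, $(P,[\omega])\in\mathcal Z$ and $\omega\wedge s_1\wedge s_2=0$.

*Rank four.* Theorem 8 gives $\dim\mathcal Z\le\frac23n+14g-12$. The plane spanned by $s_1,s_2$ lies in the support of $\omega$, and belongs to a hyperplane section of the Grassmannian of planes in that support. It thus depends on three parameters, and its basis on four more. This gives the stated bound.

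*Rank two.* Now $\varphi\ne0$, and $[\varphi]$ depends on at most $3g-3$ parameters. Fix $[\varphi]$ and a point $x$ with $\varphi(x)\ne0$. Let $W$ be a component, of dimension $d$, of the closure of the corresponding set of divisors.

A limit of the tensors in question still has rank two, so its quadratic differential is a nonzero multiple of $\varphi$. By Lemma 6(iv), every member of $W$ has triangular multiplicity at $x$. By ampleness, we can raise the multiplicity of the fixed part at $x$ a total of $d$ times, losing at most one dimension each time. Hence $d(d+1)/2\le n$, and $d\le\sqrt{2n}$.

For fixed $P$ and $[\varphi]$ there are only finitely many $[\omega]$. Indeed, among the tensors whose quadratic differential lies in $\mathbb C\varphi$, those where it vanishes form a hyperplane containing no tensor of rank two.

The plane spanned by $s_1,s_2$ must meet the support of $\omega$. So $s$ depends on at most $1+(\dim\mathcal K_P-2)+4$ parameters.

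To bound $N=\dim\mathcal K_P$, choose independent sections vanishing to orders at least $N-2$ and $N-1$ at a point outside $P$. Their Wronskian is a nonzero section of $K^2(P)$ with a zero of order at least $2N-4$. Thus $N\le n/2+2g$.

The total dimension is at most $n/2+\sqrt{2n}+5g$. Since $\sqrt{2n}\le n/6+3$, this is at most $\frac23n+5g+3$, which is less than $\frac23n+14g-5$. □

# Part III
**Irreducibility and Classification**

## 8 A solution without periods

Theorem 9 controls the dimension of the moduli space. To find its components we need two further facts: that $\operatorname{Per}$ takes the value $0$, and that $\mathcal X$ is irreducible. The first is proved here and the second in sections 9–11.

**Theorem 10.** *If $n\ge26g+12$, then $\operatorname{Per}^{-1}(0)$ is not empty.*

*Proof.* We first construct a solution with a few poles of high order, and then convert it to one with simple poles.

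*Step 1: the section $s_2$.* Fix $x_0\in M$. The periods of $\sigma^2$ are $2g$ quadratic forms on the $(2g+1)$-dimensional space $H^0(S((2g+1)x_0))$. So this space contains $s_2\ne0$ with $s_2^2=df$.

Let $N_0\le2g+1$ be the order of the pole of $s_2$. Then $f$ has degree $2N_0-1$, so $N_0\ge2$ because $g\ge1$. The section $s_2$ has $N_0+g-1$ zeros.

*Step 2: linear conditions on $s_1$.* Choose distinct points $x,y$ which are neither zeros nor poles of $s_2$. Define $N$ and $D$ by

$$\begin{aligned}
n&=2N_0+2N-2,& D&=Nx&&(n\text{ even}),\\
n&=2N_0+2N-3,& D&=(N-2)x+2y&&(n\text{ odd}).
\end{aligned}$$

Then $N\ge11g+6$.

Let $V\subset H^0(S(D))$ consist of the sections $\sigma$ for which $\sigma s_2$ is exact. In the odd case, write $\sigma=\sum a_jz^j$ at $y$ in the coordinate $z=f-f(y)$, and require also that $a_1=0$. Exactness of $\sigma s_2$ gives $a_{-1}=0$, so $\sigma^2$ has no residue at $y$. In either case $V$ has codimension at most $2g+3$, and $\sigma^2$ has no residues for $\sigma\in V$.

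Call $\sigma\in V$ *good* if it has poles of full order along $D$, and is nonzero at $x_0$ and at every zero of $s_2$. To see that good sections exist, let $\sum e_iz_i$ be the divisor of zeros of $s_2$, and put

$$D'=(N_0-1)x_0+D-D_{\rm red}-\sum(e_i+1)z_i .$$

Its degree is at least $N-4g-2\ge2g+4$. So there is $h\in H^0(\mathcal O(D'))$ with exactly the indicated orders at these points and, in the odd case, with no $z^2$ term at $y$. Then $dh/s_2$ is good. The good sections are thus the complement of finitely many hyperplanes in $V$.

*Step 3: quadratic conditions on $s_1$.* Let $\alpha$ be a closed, nonexact form vanishing near $D$, with primitive $a$ on $\widetilde M$. Suppose $\sigma\ne0$ lies in the radical of the bilinear form $\int\alpha\wedge\sigma\sigma'$ on $H^0(S(D))$. By Serre duality there is a unique smooth section $\tau$ of $S(-D)$ with $\bar\partial\tau=-\alpha^{0,1}\sigma$.

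The Wronskian of $\sigma$ and $a\sigma+\tau$ lies in $H^0(K^2(x+y))$. It is nonzero, because $a+\tau/\sigma$ has nonzero periods. This defines a homogeneous quadratic map from the radical to a space of dimension $3g-1$, with no nontrivial zero. So the radical has dimension at most $3g-1$.

Let $H$ be any hyperplane of $V$. Every nontrivial combination of the $2g$ period quadrics has rank on $H$ at least

$$N-(3g-1)-2(2g+4)\ge4g-1 .$$

The set where their differentials are dependent is the union of the radicals of these combinations. Its codimension in $H$ is therefore at least $(4g-1)-(2g-1)=2g$. Hence the common zero set of the quadrics has codimension $2g$ in $H$.

It follows that no component of their zero set in $V$ lies in a hyperplane. So there is a good section $s_1$ with $s_1^2$ exact.

*Step 4: simple poles.* Let $F$ be a symmetric meromorphic matrix with $dF=ss^t$, whose constant of integration is general. Put

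$$\Delta=\det F,\qquad \tilde s=F^{-1}s .$$

Then $\tilde s\tilde s^t=-d(F^{-1})$ is exact.

At each pole of $s$, one section has a pole of order $k\ge2$ and the other is finite and nonzero. After exchanging and rescaling, say $s_1\sim z^{-k}$ and $s_2\sim1$. Then $F_{22}(0)\ne0$, so $\Delta$ has a pole of order $2k-1$. The section $\tilde s_1=(F_{22}s_1-F_{12}s_2)/\Delta$ is holomorphic there. Moreover

$$\Delta\,\tilde s_2=F_{11}s_2-F_{12}s_1\sim\Big(\frac1{1-2k}-\frac1{1-k}\Big)z^{1-2k},$$

so $\tilde s_2$ is finite and nonzero. The orders $2k-1$ add up to $n$. Thus $\Delta$ has $n$ zeros, and away from them $\tilde s$ is finite and nonzero.

By Sard's theorem, applied to the constant of integration, these zeros are simple. At each of them $s^t\operatorname{adj}(F)\,s=d\Delta\ne0$, so $\tilde s$ has a simple pole. Write $\tilde s=v/z+c+\cdots$ with $v\neq0$. Exactness gives $vc^t+cv^t=0$, so $c=0$. Thus $\tilde s$ defines a point of $\operatorname{Per}^{-1}(0)$. □

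## 9 The skew form for general end conditions

We need a local version of the skew form of [10] which remains valid when ends collide.

For an effective divisor $D$, the space $V_D=H^0(S(D)/S(-D))$ carries the nondegenerate symmetric form $\sum\operatorname{res}\sigma\tau$. An *end condition* at $D$ is a maximal isotropic subspace $\theta\subset V_D$. We identify it with the corresponding space of germs, and write $\mathcal K(\theta)$ for the global sections of $S(D)$ with germs in $\theta$. The end conditions of degree $d$ form a smooth projective bundle $\mathcal G_d$ of isotropic Grassmannians over $M_d$.

For reduced $P$, the vanishing of constant terms is an end condition $\theta_P$, and $\mathcal K(\theta_P)=\mathcal K_P$. Let $\Gamma_d\subset\mathcal G_d$ be the closure of the set of these $\theta_P$. It is irreducible of dimension $d$. Lemma 4 describes holomorphic families in $\Gamma_2$ and $\Gamma_3$.

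**Lemma 11.** *Let $\theta_t$ be a holomorphic family of end conditions of degree at least $g$.*

(i) *Near $t=0$ there are skew forms $\Omega_t$ on $\mathcal K(\theta_0)$, holomorphic in $t$, with $\Omega_0=0$ and $\dim\ker\Omega_t=\dim\mathcal K(\theta_t)$.*

(ii) *If $\sigma,\tau\in\mathcal K(\theta_0)$ and $\sigma_t\in\theta_t$ is a holomorphic family of germs with $\sigma_0=\sigma$, then $\dot\Omega(\sigma,\tau)=\sum\operatorname{res}\dot\sigma\tau$. In particular, for the motion of a simple end $p$,*

$$\frac{\partial\Omega}{\partial p}(\sigma,\tau)=\tfrac12\operatorname{res}_p(\sigma\tau'-\tau\sigma')\,dz .$$

*Proof.* The space $H_t=H^0(S(D_t))$ is maximal isotropic in $V_{D_t}$, and $\mathcal K(\theta_t)=H_t\cap\theta_t$. Choose a subbundle $C_t\subset H_t$ complementary to $\mathcal K(\theta_0)$ at $t=0$.

In $C_t^\perp/C_t$, the images of $H_t$ and $\theta_t\cap C_t^\perp$ are maximal isotropic subbundles. They coincide at $t=0$, and their intersection is isomorphic to $\mathcal K(\theta_t)$. The second is therefore the graph of a skew form on the first. This proves (i).

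To first order, $\Omega_t(\sigma,\tau)$ is $\sum\operatorname{res}\sigma_t\tau_t$, where $\tau_t\in H_t$ extends $\tau$. The term $\sum\operatorname{res}\sigma\dot\tau$ vanishes by the residue theorem. For a moving end take $\sigma_t(z)=\sigma(z-t)$. This proves (ii). □

Thus $\dim\mathcal K(\theta)$ has constant parity on $\Gamma_n$. Adding one simple end changes the parity, since the old and new conditions meet in codimension one and so lie in opposite families of maximal isotropic subspaces. Let $m\in\{2,3\}$ have the parity belonging to degree $n$, and put

$$r=\binom m2,\qquad \mathcal W_n=\{P\in M_n\text{ reduced}\mid\dim\mathcal K_P\ge2\}.$$

This is the determinantal variety of [10]. It is locally the locus where a skew matrix has corank at least $m$. So each of its components has codimension at most $r\le3$.

Call a point in a family of end conditions *transverse* if $\dim\mathcal K=m$ and $d\Omega$ has rank $r$. Near such a point, the locus $\dim\mathcal K\ge2$ is the submanifold $\Omega=0$.

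We shall use the following consequence of Lemma 11(ii).

> (∗) Fix an end condition at $B$. Let $P$ run through an irreducible family, of codimension $c$, of reduced divisors disjoint from $B$. At a general member, the map $\bigwedge^2\mathcal K\to\mathbb C^P$ which records the polar parts of $\varphi$ has rank at most $c$. Every nonzero element of its kernel of rank at most four is an obstruction relative to $B$.

Indeed, near a general member $\dim\mathcal K$ is constant along the family, so $\Omega$ vanishes along it. The map in question is a constant multiple of the transpose of $d\Omega$.

Taking $B=0$ and $c=0$, and using Theorem 8(i), we find:

$$\dim\mathcal K_P\le1\quad\text{for a general reduced }P\text{ of degree greater than }12g-9. \tag{9.1}$$

## 10 Removing two ends

**Lemma 12.** *Let $n>12g+44$, and let $W$ be a component of $\mathcal W_n$. Then there is a component $W'$ of $\mathcal W_{n-2}$, containing a transverse point, such that $2x+P\in\overline W$ for all $x\in M$ and $P\in W'$.*

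*Proof.* Since $\iota(\overline W)\ge n-9>1$, Lemma 7 gives a member of $\overline W$ with a double point. Keeping a double point near it is one equation. So $\overline W$ contains a family $Y$, of dimension at least $n-4$, of divisors

$$2x+B+P_1$$

with a constant pattern of multiplicities. Here the three supports are disjoint, $P_1$ is reduced, and every point of $B$ is multiple. Put $b=\deg B$ and $n_1=n-b-2$. Such a divisor has at most $n-1-b/2$ distinct points. Hence $b\le6$.

The closure of $W$ in $\Gamma_n$ has dimension at least $n-4$ over $Y$. Restricting an end condition to $2x+B$ gives a point of $\Gamma_{b+2}$ over a nonreduced divisor. These points form a set of dimension at most $b+1$. So we can fix $x$, $B$ and the end condition there in such a way that $P_1$ still moves in a family of dimension at least $n_1-3$. By Lemma 4(i), the condition at $x$ is simply that sections be holomorphic.

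The hypothesis gives $n_1>12g+6b$. By Theorem 8(i), a general $P_1$ in this family carries no obstruction relative to $B$. We apply (∗) with $c\le3$. If $\mathcal K$ contained a four-dimensional subspace, its six-dimensional exterior square would contain an obstruction. So $\dim\mathcal K=m$. Every element of $\bigwedge^2\mathcal K$ now has rank at most two, and the map in (∗) is injective.

We have found a point of the closure of $W$ in $\Gamma_n$ which is transverse for the motions of $P_1$ alone. Near it, use the smooth parameter space

$$\mathcal G_b\times M_2\times M_{n_1},$$

with the end conditions of Lemma 4(i) on the second factor. Coordinates on that factor are the center of the pair and $e$. The locus $\Omega=0$ is a graph: $r$ of the points of $P_1$ are holomorphic functions of all the other parameters.

Choose a point of $W$ on this graph. Keep the other free parameters fixed and move $e$ to zero. For $e\ne0$ we pass through reduced divisors which are smooth points of $\mathcal W_n$, so we stay in $W$. At $e=0$ we arrive at $2x'+P_0$, where $P_0\in\mathcal W_{n-2}$ is transverse and $x'\notin P_0$. Let $W'$ be the component through $P_0$.

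Near $2x'+P_0$, the locus $\Omega=0$ in $M_n$ is a connected manifold on which $e$ is a coordinate. Its part $e\ne0$ is connected and dense, and lies in $W$. Its part $e=0$ consists of the divisors $2x+P$ with $(x,P)$ in an open subset of $M\times W'$. The lemma follows because $M\times W'$ is irreducible. □

## 11 Irreducibility

**Theorem 13.** *If $n>60g$, then $\mathcal W_n$ is irreducible.*

*Proof.* It is nonempty by Theorem 10. We shall construct a connected space $\mathcal V$ of triple collisions, with a locally constant map onto the set of components of $\mathcal W_n$.

*Step 1: removing pairs.* Let $W$ be a component. Since $n-4>12g+44$, we can apply Lemma 12 $r$ times. This gives a transverse $P_0\in\mathcal W_{n-2r}$ with

$$2y_1+\dots+2y_r+P_0\in\overline W\qquad\text{for all }y_1,\dots,y_r\in M. \tag{11.1}$$

Write $P_0=x_1+\dots+x_r+P'$, choosing the $x_i$ so that the derivatives $\partial\Omega/\partial x_i$ are independent. Do this for each of the finitely many components. Then fix a meromorphic function $z$ which is a local coordinate at all the chosen $x_i$.

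*Step 2: the space $\mathcal V$.* Now let $x_1,\dots,x_r$ be any distinct points at which $z$ is a local coordinate. Let $P'$ be any reduced divisor of degree $n-3r$ disjoint from them. Put the family of Lemma 4(ii) at $x_i$, in the coordinate $z-z(x_i)$, with parameters $(e_i,\lambda_i)$.

This gives an $n$-dimensional holomorphic family of end conditions. Its map to $M_n$ is a local isomorphism wherever all $e_i\neq0$. We disregard the ordering of the indices $i$.

Let $\mathcal V$ be the set of parameter values at which all $e_i=0$, $\dim\mathcal K=m$, and the derivatives $\partial\Omega/\partial\lambda_i$ are independent. Near a point of $\mathcal V$, the locus $\Omega=0$ is the graph of a holomorphic function $\lambda(x,e,P')$. The reduced divisors on this graph are the complement of a proper analytic subset. They therefore form a connected set of smooth points of $\mathcal W_n$, and lie in exactly one component. This defines the locally constant map.

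Every component $W$ is attained. Take $x_i$ and $P'$ from Step 1, with $e=\lambda=0$. The resulting end condition imposes the same requirements as $\theta_{P_0}$. The space $\theta_\lambda$ is spanned by $z^{-1}+\lambda z^{-2}$, by $z-\lambda$, and by the multiples of $z^2$. To first order it is the translate of $\theta_0$ by $\lambda$. So $\partial\Omega/\partial\lambda_i=\partial\Omega/\partial x_i$ by Lemma 11(ii), and this point belongs to $\mathcal V$.

Since

$$(z-u)^2(z+2u)=z^3+3ez+e\lambda\qquad\text{for }e=-u^2,\ \lambda=-2u,$$

the divisors (11.1) with $y_i$ close to but different from $x_i$ correspond to nearby parameter values with all $e_i\ne0$. They are limits of points of $W$. So the graph contains points of $W$, as required.

It remains to prove that $\mathcal V$ is connected. It is étale over the irreducible variety of pairs $(x_1+\dots+x_r,\,P')$. So we may restrict to any dense Zariski open subset of that variety.

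*Step 3: the case $m=2$.* Here $r=1$. By (9.1) and parity, we may assume that $\mathcal K_{P'}$ is spanned by one section $\sigma$, with $\sigma(x_1)\ne0$. If $\dim\mathcal K=2$, then $\mathcal K$ contains a nonzero section without a pole at $x_1$. This section is a multiple of $\sigma$, so

$$\sigma(x_1)+\lambda_1\sigma'(x_1)=0 .$$

This determines $\lambda_1$. Hence the étale map is injective, and $\mathcal V$ is connected.

*Step 4: the case $m=3$.* Here $r=3$. By (9.1) and parity, we may assume that $\mathcal K_{P'}=0$. Counting conditions, there is then a unique section $\sigma_i$ which satisfies $\theta_{P'}$ and whose only other pole is at $x_i$, with polar part

$$\frac1{z-z(x_i)}+\frac{\lambda_i}{(z-z(x_i))^2}.$$

The residue theorem for $\sigma_i^2$ shows that $\sigma_i$ satisfies $\theta_{\lambda_i}$ at $x_i$. Every element of $\mathcal K$ is a combination of the $\sigma_i$. So $\dim\mathcal K=3$ exactly when

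$$G_{ij}:=\sigma_i(x_j)+\lambda_j\sigma_i'(x_j)=0\qquad(i\ne j). \tag{11.2}$$

The residue theorem for $\sigma_i\sigma_j$ gives $G_{ij}=-G_{ji}$. Thus (11.2) consists of three equations, of multidegrees $(1,1,0)$, $(0,1,1)$ and $(1,0,1)$ in $\lambda$. By Bézout's theorem it has at most two isolated solutions.

We show that there are two, and that monodromy exchanges them. Fix $P'$. In a small disc away from $P'$, translate $z$ and place the three points at $-\varepsilon,0,\varepsilon$. Put $\lambda_i=\varepsilon\nu_i$. The regular parts of the $\sigma_i$ stay bounded as $\varepsilon\to0$. So $\varepsilon G_{ij}$ extends holomorphically to $\varepsilon=0$, with value

$$d^{-3}\big(d^2+d(\nu_i-\nu_j)-2\nu_i\nu_j\big),\qquad d=j-i .$$

The limiting equations are

$$1+\nu_1-\nu_2-2\nu_1\nu_2=0,\quad 1+\nu_2-\nu_3-2\nu_2\nu_3=0,\quad 2+\nu_1-\nu_3-\nu_1\nu_3=0 .$$

They are equivalent to

$$\nu_1=\frac{\nu_2-1}{1-2\nu_2},\qquad \nu_3=\frac{1+\nu_2}{1+2\nu_2},\qquad 5\nu_2^2=1 .$$

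For small $\varepsilon\neq0$ there are therefore two nondegenerate solutions of (11.2), with

$$\lambda_2=\pm\varepsilon/\sqrt5+O(\varepsilon^2).$$

Move $\varepsilon$ to $-\varepsilon$ along a half circle. The unordered triple returns to itself, with its middle point fixed, and the two solutions are exchanged.

So over a dense Zariski open set, the isolated solutions of (11.2) form a connected double covering. The part of $\mathcal V$ over this set is Zariski open in the covering, and hence connected. □

**Corollary 14.** *If $n>60g$, then $\mathcal X$ is irreducible.*

*Proof.* Let $N$ be the general value of $\dim\mathcal K_P$ on a component of $\mathcal X$. By Lemma 1, the image of this component in $M_n$ has codimension at most $2N-3$.

Suppose $N\ge4$. The cone of tensors of rank at most four in $\bigwedge^2\mathbb C^N$ has dimension $4N-10$. By (∗), a general $P$ in the image carries a cone of obstructions of dimension at least $2N-7\ge1$. Theorem 8(ii) gives $2N-7\le10g-8$. So the image has dimension at least $n-10g+4$. Theorem 8(i) then gives

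$$3(n-10g+4)\le2n+12g-9,$$

that is, $n\le42g-21$. This is a contradiction.

So $N=m$ on every component. The part of $\mathcal X$ where $\dim\mathcal K_P=m$ is therefore dense. It is open in a vector bundle over an open subset of $\mathcal W_n$, and so is irreducible by Theorem 13. □

## 12 The moduli spaces

**Theorem 15.** *Let $M$ be any compact Riemann surface of genus $g\ge1$, let $S$ be any spin structure on $M$, and let $n>60g$.*

(i) *The map $\operatorname{Per}:\mathcal X\to\mathbb C^{6g}$ is onto. Every fiber has pure dimension $n+3-6g$, and the general fiber is irreducible.*

(ii) *The moduli space $\mathcal M_n(M,S)$ is nonempty and path connected, and has real dimension $2n+2-6g$ at every point.*

(iii) *It contains a dense open connected manifold whose complement has real dimension at most $\frac43n+28g-14$.*

*Proof of (i):* Since $n>60g$, we have

$$\tfrac23n+14g-5<n+3-6g .$$

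By Lemma 1 and Theorem 9, the regular points are dense in every fiber. This gives the dimension of the fibers.

By Theorem 10, the fiber over $0$ then contains a regular point. So $\operatorname{Per}$ has a holomorphic section, with values in $\mathcal X^{\rm reg}$, over a ball $O$ about $0$. By homogeneity, $\mathcal X^{\rm reg}$ maps onto $\mathbb C^{6g}$.

A morphism of complex varieties is a topological fiber bundle over some dense Zariski open subset of its target [18, Corollaire 5.1]. Let $\mathcal U$ be such a set for the restriction of $\operatorname{Per}$ to $\mathcal X^{\rm reg}$. By homogeneity we may take $\mathcal U$ invariant under scaling.

The components of the fibers form a covering space of $\mathcal U$, which is connected by Corollary 14. This covering has a section over $\mathcal U\cap O$. Every loop in $\mathcal U$ can be scaled into $O$, so the covering has degree one. Thus the regular part of each fiber over $\mathcal U$ is connected, and these fibers are irreducible.

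*Proof of (ii) and (iii):* The set $R=\mathcal X^{\rm reg}\cap\operatorname{Per}^{-1}(\Lambda)$ is a real manifold of dimension $2n+6-6g$. It is dense in $\operatorname{Per}^{-1}(\Lambda)$, since it is dense in each fiber.

The map $R\to\Lambda$ is a surjective submersion. Its fibers over $\mathcal U\cap\Lambda$ are connected, and $\mathcal U\cap\Lambda$ is dense in $\Lambda$ because $\Lambda$ is a real form of $\mathbb C^{6g}$. If $R$ were the disjoint union of two nonempty open sets, their images would be open and would cover $\Lambda$. They would then overlap at a point of $\mathcal U$, disconnecting the fiber there. So $R$ is connected.

The real algebraic set $\operatorname{Per}^{-1}(\Lambda)$ is therefore connected, and hence path connected. By Theorem 9, the complement of $R$ in it has real dimension at most $\frac43n+28g-10$. Now divide by the free proper action of the four-dimensional group $\mathbb R^+\times\mathrm{SU}(2)$. □

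Let $\mathcal M_{g,n}$ be the space of all complete oriented immersed minimal surfaces of genus $g$ with $n$ embedded planar ends, modulo orientation-preserving similarities and reparametrizations.

An orientation-preserving Möbius transformation which sends a point off such a surface to infinity compactifies it to an immersed Willmore surface [4]. The spin structure induced by this compactification agrees with $S$ away from the ends, and hence everywhere.

**Theorem 16.** *Let $g\ge1$ and $n>60g$.*

(i) *The space $\mathcal M_{g,n}$ has real dimension $2n-4$ at every point.*

(ii) *It has exactly two path components, distinguished by the Arf invariant. Each contains surfaces of every conformal type.*

(iii) *Two surfaces lie in the same component if and only if their compactifications are regularly homotopic as immersed surfaces.*

*Proof.* Fix a topological spin structure, and let $M$ vary over Teichmüller space $\mathcal T$. The manifolds $\mathcal E$ and the functions of section 2 vary holomorphically. So the sets $R$ of the preceding proof fit together into a manifold which submerses onto $\mathcal T$ with connected fibers. This manifold is connected. It is dense in the real analytic set of all solutions, and its complement has smaller dimension.

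For $g\ge2$, the real dimension modulo similarities is

$$(2n+2-6g)+(6g-6)=2n-4 .$$

For $g=1$, we add two for $\mathcal T$ and subtract two for the translations of the torus, which act with finite stabilizers. The result is again $2n-4$. The mapping class group acts properly discontinuously, so (i) follows.

The mapping class group has exactly two orbits on spin structures, distinguished by the Arf invariant [9]. With Theorem 15, this proves (ii). Finally, two closed orientable immersed surfaces of the same genus are regularly homotopic exactly when their Arf invariants agree ([15]; see also [10, Theorem 6]). This proves (iii). □

## 13 The range of the theorems

Theorem 15(ii) cannot hold for $n<3g-1$, where the stated dimension is negative. So its hypothesis has the right order of growth in $g$. We have not determined the optimal constant.

It is natural to ask whether $\mathcal M_{g,n}$ has dimension $2n-4$ whenever it is nonempty. The arguments above do not settle this for $g\ge1$ and $n\le60g$. Nor do they treat nonorientable surfaces.

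In genus zero the dimension formula needs no restriction. Theorem 3 and Lemma 5 hold there with the same proofs. Since $H^0(K^2)=H^0(K^4)=0$, there are no obstructions, and every point of $\mathcal X$ is regular. Dividing by similarities and by the automorphisms of the sphere gives real dimension $2(n+3)-4-6=2n-4$ for every $n\ge4$ for which examples exist.
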